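\documentclass[12pt]{amsart}
\usepackage[a4paper,margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\newtheorem{mainthm}{Theorem}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\numberwithin{equation}{section}
\newcommand{\KK}{\mathbb K}\newcommand{\LL}{\mathbb L}\newcommand{\GG}{\mathbb G}
\newcommand{\FF}{\mathbb F}\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}\newcommand{\PP}{\mathbb P}
\newcommand{\DD}{\mathbb D}\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Gm}{\mathbf G_m}\newcommand{\cK}{\mathcal K}\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}\newcommand{\fg}{\mathfrak g}\newcommand{\fI}{\mathfrak i}
\newcommand{\an}{\mathrm{an}}\newcommand{\dist}{\mathrm d}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Hom}{Hom}
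\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\supp}{supp}

\title[Bogomolov property for arbitrary heights on curves]{Bogomolov property of $p$-adic Lie extensions for arbitrary heights on curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Bogomolov property, adelic heights, $p$-adic Lie groups, Galois representations}
\subjclass[2020]{11G50; 11F80; 37P30}

\begin{document}

\begin{abstract}
Let $\LL/\KK$ be a $p$-adic Lie extension of a number field whose Lie algebra is spanned by inertia above $p$. Under stronger assumptions, Conti and Terracini proved that the Weil height has a gap at $0$ on $\LL$. We treat every nef adelic height on every curve, and all points of bounded degree over $\LL$. Only finitely many of these points have small height, unless the height is commensurable with a canonical height on $\Gm$ or on an elliptic curve, and this group has infinite $p$-power torsion over a finite extension of $\LL$. On such groups, and on all abelian varieties, the small points are division points of points of bounded degree. If the Lie algebra is reductive, every such height therefore has a gap at $0$.
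\end{abstract}

\maketitle

\section*{Introduction}

\noindent A set of algebraic points has the \emph{Bogomolov property} (B) for a height $h\ge0$ if the positive values of $h$ on it stay away from $0$. The notion is due to Bombieri and Zannier \cite{BZ}. For the Weil height, it holds on the maximal abelian extension $\KK^{\mathrm{ab}}$ of a number field \cite{AZ} and on the torsion field of an elliptic curve over $\Q$ \cite{Hab}. Amoroso and Terracini \cite{AT} proposed to study it on the fields cut out by Galois representations.

Let $\KK$ be a number field and $\LL/\KK$ a Galois extension whose group $\GG$ is a $p$-adic Lie group, with Lie algebra $\fg$. For odd $p$, Conti and Terracini \cite[Theorem 1]{CT} proved that $\LL$ has (B) for the Weil height under three assumptions:
\begin{description}
\item[\rm(LPTR)] at some place above $p$, inertia is open in the decomposition group;
\item[\rm(NC)] the conjugates of this decomposition group generate all deep graded pieces of a Lie filtration of $\GG$;
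\item[\rm(CE)] a central element of $\GG$ acts on $\mu_{p^\infty}(\LL)$ as an integer $g>1$.
\end{description}
Their method was extended to infinite base fields in \cite{CPT}, and applied to radical extensions in \cite{CDPT}; see \cite{Ter} for a survey. These works concern the Weil height. For other heights, the closest results are over abelian extensions. After Dvornicich and Zannier \cite{DZ}, Ferraguti and Pagano \cite{FP} proved that a rational map has finitely many points of small canonical height in $\KK^{\mathrm{ab}}$, unless it is a power, Chebyshev or CM Latt\`es map. Moduli of polynomials over abelian extensions are studied in \cite{GRZ}.

We extend the theorem of Conti and Terracini to all heights on all curves, and to points of bounded degree over $\LL$. A \emph{height} on a projective variety will mean a non-negative function $h_{\overline{\mathcal L}}$, where $\overline{\mathcal L}$ is an ample line bundle with a semipositive adelic metric in the sense of \cite{Zh95}. For a variety $X$ over $\KK$ we put
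\[X(\LL)_\delta=\{x\in X(\Qb):[\LL(x):\LL]\le\delta\}.\]
We replace (LPTR) and (NC) by a weaker condition (see Proposition \ref{fields}), saying that \emph{inertia generates}:
\begin{description}
\item[\rm(IG)] $\fg$ is spanned by the Lie algebras $\fI_w$ of the inertia groups $I_w\subseteq\GG$, where $w$ runs over the places of $\LL$ above $p$.
\end{description}

\begin{mainthm}\label{main1}
Assume that $\LL/\KK$ satisfies {\rm(IG)} and that $\fg$ is reductive. Then $C(\LL)_\delta$ has {\rm(B)} for every curve $C$ over $\KK$, every height on $C$ and every $\delta\ge1$.
\end{mainthm}

For most heights we prove finiteness, with no assumption on the structure of $\fg$. Let $B$ be $\Gm$ or an abelian variety, written additively, and let $\hat h$ be the Weil height or a N\'eron--Tate height attached to a symmetric ample line bundle. It extends to $B(\Qb)\otimes\R$. We call a height $h$ on a curve $C$ \emph{$\LL$-special} if there is such a group $B$ of dimension $1$, with smooth completion $\overline B$, satisfying two conditions:
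\begin{itemize}
\item[(a)] there are a curve $D$, finite morphisms $\pi:D\to C$ and $\pi':D\to\overline B$, a real $\lambda>0$ and $P_0\in B(\Qb)\otimes\R$ such that $h(\pi z)=\lambda\hat h(\pi'z-P_0)$ whenever $\pi'z\in B(\Qb)$;
\item[(b)] $B(\LL\KK')[p^\infty]$ is infinite for some number field $\KK'$.
\end{itemize}

\begin{mainthm}\label{main2}
Assume {\rm(IG)}. If a height $h$ on a curve $C$ is not $\LL$-special, then for every $\delta$ there is $\varepsilon>0$ such that $\{x\in C(\LL)_\delta:h(x)<\varepsilon\}$ is finite.
\end{mainthm}

The exceptions are real: if $h$ is $\LL$-special with $P_0=0$, the torsion of $B$ gives infinitely many zeros of $h$ of bounded degree over $\LL$. They are handled by the next result.

\begin{mainthm}\label{main3}
Assume {\rm(IG)}. Let $B$ be $\Gm$ or an abelian variety over $\KK$, and let $\delta\ge1$.
\begin{itemize}
\item[(i)] There are $\varepsilon>0$ and a number field $\KK'$ such that every $P\in B(\LL)_\delta$ with $\hat h(P)<\varepsilon$ has a positive multiple of degree at most $\delta$ over $\KK'$.
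\item[(ii)] If $\fg$ is reductive, then $B(\LL)_\delta$ has {\rm(B)}.
\item[(iii)] If {\rm(CE)} holds, then $\LL$ has {\rm(B)} for the Weil height.
\end{itemize}
\end{mainthm}

Part (iii) contains \cite[Theorem 1]{CT}. The field $\Q(\mu_{p^\infty},2^{1/p^\infty})$ shows that reductivity cannot be dropped from Theorem \ref{main1}. Here are some concrete cases.

\begin{maincor}\label{cor}
The assumptions of Theorem \ref{main1} hold for $\KK(E[p^\infty])$, for every elliptic curve $E/\KK$ and every $p$. They also hold for the field cut out by any $\mathfrak p$-adic representation of a cuspidal newform of weight at least $2$.

Whenever {\rm(IG)} holds, each of the following sets has only finitely many elements of any given degree over $\LL$:
\begin{itemize}
\item[(i)] the preperiodic points, and the iterated preimages of a given point, of a map $f\in\KK(z)$ of degree at least $2$ that is not conjugate to a power, signed Chebyshev or Latt\`es map;
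\item[(ii)] the parameters $c$ for which $z^2+c$ is postcritically finite;
\item[(iii)] the zeros of any height on any curve, provided that $\fg=[\fg,\fg]$.
\end{itemize}
\end{maincor}

The proof of Theorem \ref{main2} has three steps.
\begin{itemize}
\item[(1)] As in \cite{CT}, Sen's theorem shows that a point $x$ is $p$-adically close to its conjugates $\sigma x$ in the last layers of the tower. As in \cite{FP}, equidistribution then confines $(x,\sigma x)$ to a curve. Using all these layers at once, we get a \emph{divisible} group acting by correspondences.
\item[(2)] A general height has no dynamics with which to classify the correspondences. We show instead that they generate finite equivalence relations.
\item[(3)] A $p$-adic Rolle theorem shows that the monodromy of the correspondences normalizes the divisible group. The group then acts on a single curve, which must be a completion of $\Gm$ or an elliptic curve.
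\end{itemize}

We do not know how to remove (IG), although the unramified Fontaine--Mazur conjecture predicts it whenever only finitely many primes ramify. Step (3) is one-dimensional, so general heights in higher dimension are not covered. Neither are adelic representations.

\subsection*{Notation}
The prime $p$ is arbitrary. Curves are smooth, projective and geometrically irreducible, except for curves drawn on a surface, which may be singular. We write $G_\kappa$ for the absolute Galois group of a field $\kappa$. A sequence of points is \emph{small} if its height tends to $0$, and \emph{generic} if each proper closed subvariety contains only finitely many terms.

\section{Ramification in the last layers of the tower}\label{sec:sen}

Replacing $\LL/\KK$ by $\LL\KK'/\KK'$, with $\KK'/\KK$ finite, affects neither $\fg$ nor (IG). We may thus assume that $\GG=\exp\Lambda$ is uniform \cite{DDMS}, where $\Lambda\subset\fg$ is a lattice. Put $\GG_n=\exp(p^n\Lambda)$ and $\LL_n=\LL^{\GG_n}$. For $n\ge2k$, the map $X\mapsto\exp(p^nX)$ identifies $p^{-k}\Lambda/\Lambda$ with $\GG_{n-k}/\GG_n$, and
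\begin{equation}\label{central}
\GG_k\text{ centralizes }\GG_{n-k}/\GG_n.
\end{equation}
Let $\Lambda_w=\Lambda\cap\fI_w$. For large $n$ we have $I_w\cap\GG_n=\exp(p^n\Lambda_w)$.

\begin{lemma}\label{generate}
Assume {\rm(IG)}. There are a finite set $\mathcal W$ of places above $p$ and an integer $c_0$ such that, for fixed $k$ and large $n$, the groups $I_w\cap\GG_{n-k-c_0}$ with $w\in\mathcal W$ generate a subgroup of $\GG/\GG_n$ containing $\GG_{n-k}/\GG_n$.
\end{lemma}
\begin{proof}
Choose $\mathcal W$ and $c_0$ with $\sum_{w\in\mathcal W}\Lambda_w\supseteq p^{c_0}\Lambda$.
\end{proof}

Fix a place $w\mid p$ with $I_w$ infinite, and an embedding $\Qb\subset\C_p$ inducing it. Let $K$ be the closure of $\KK$, let $e$ be its absolute ramification index, and let $\Gamma(u)\subset G_K\subset G_\KK$ be the upper ramification groups. Each algebraic number is fixed by $\Gamma(u)$ for large $u$. Write $I(u)$ for the image of $\Gamma(u)$ in $\GG$, and put $I_n=I_w\cap\GG_n$. Sen's theorem \cite{Sen72}, in the form recalled in \cite[Appendix A]{CT}, gives $c>0$ such that $I(ne+c)\subseteq I_n\subseteq I(ne-c)$ for all $n$. Put $u(n,k)=(n-k)e-c$ and fix an integer $c_1\ge(2c+2)/e$. For fixed $k$ and large $n$,
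\begin{equation}\label{sen}
I_{n-k}\subseteq I(u(n,k))\subseteq I(u(n,k)-2)\subseteq I_{n-k-c_1}.
\end{equation}

The following form of the metric inequality of \cite[\S1]{CT} also applies to numbers outside $\LL$.

\begin{lemma}\label{metric}
Let $u\ge1$ and $g\in\overline K^\times$. Suppose that $\Gamma(u-1)$ acts on the orbit $\Gamma(u-1)g$ through a group of order at most $N$. Then
\[|\sigma g/g-1|\le p^{-1/(eN)}\qquad\text{for all }\sigma\in\Gamma(u).\]
\end{lemma}
\begin{proof}
Let $M$ be generated over $K$ by the orbit, and let $F$ be the Galois closure of $M^{\Gamma(u-1)}$ over $K$. Then $MF/F$ is Galois of degree at most $N$. The normal subgroup $\Gamma(u-1)$ fixes $F$, so the Herbrand function $\psi_{F/K}$ has slope $e(F/K)$ on $(u-1,u)$. Hence $\psi_{F/K}(u)\ge e(F/K)$.

Now $\sigma$ lies in the ramification group of $G_F$ of upper index $\psi_{F/K}(u)$. Its image in $\Gal(MF/F)$ therefore has lower index at least $e(F/K)$. Thus $v_p(\sigma g/g-1)\ge e(F/K)/e(MF/\Q_p)\ge1/(eN)$.
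\end{proof}

\section{Consequences of equidistribution}

We use the following facts about heights.
\begin{description}
\item[\rm(H1)] Heights satisfy Northcott's theorem. Sums of heights, sums on products, and pull-backs by finite morphisms are heights. So is the norm $z\mapsto\sum_{y\in\pi^*z}h(y)$ along a finite morphism $\pi$ of curves, because norms preserve nefness of models and subharmonicity.
\item[\rm(H2)] Let $h$ be a height on a geometrically irreducible projective variety $Y$ over a number field $\KK'$, and fix an embedding $\Qb\subset\C_v$. The $G_{\KK'}$-orbits of any generic small sequence equidistribute in the analytic space $Y^\an$ over $\C_v$, towards the normalized curvature measure $\mu_Y$ \cite[Theorem 3.1]{Yuan}. (The height of $Y$ is $0$ by Zhang's inequalities \cite{Zh95}.) This measure is independent of $\KK'$ and gives no mass to proper subvarieties \cite{CLT}.
\item[\rm(H3)] Two heights on a curve with a common generic small sequence are proportional. This follows from the Hodge index theorem \cite[Theorem 1.3]{YZ}.
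\end{description}
Let $\pi:Y\to C$ be a finite morphism of curves, let $h$ be a height on $C$ with a generic small sequence, and give $Y$ the height $h\circ\pi$. Then
\begin{equation}\label{support}
\supp\mu_Y=\pi^{-1}(\supp\mu_C).
\end{equation}
Indeed, by (H2) the measure on a Galois closure of $\pi$ is invariant under the Galois group, and it pushes forward to $\mu_Y$ and to $\mu_C$.

\subsection{Independent small points are not close}
We work over $\C_p$. Let $t\in\Qb(C)$ be non-constant, and let $t_1,t_2$ be its pull-backs to $C\times C$. For $r<1$ and a finite set $S\subset\Qb$, let $\cN_{r,S}\subset(C\times C)^\an$ be the closed set where $t_1$ or $t_2$ has a pole, or
\[|t_1-t_2|\le r|t_1-b|\qquad\text{for all }b\in S.\]

\begin{lemma}\label{separate}
Let $(z_i,z_i')$ be a generic small sequence in $C\times C$, and let $r<1$ and $\eta>0$. There is a finite set $S$ such that, for large $i$, the proportion of conjugates of $(z_i,z_i')$ lying in $\cN_{r,S}$ is less than $\eta$.
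\end{lemma}
\begin{proof}
By (H2) it suffices to show that $\bigcap_S\cN_{r,S}$ is $\mu_{C\times C}$-null. Outside a proper subvariety, its points satisfy $0<|t_1-t_2|\le r\inf_b|t_2-b|$. For rationals $0<s<s'$, let $Z\subset C^\an$ be the closed set where $|t-b|\ge s'$ for all $b\in\Qb$. It is then enough to show that $\{|t_1-t_2|<s\}\cap\mathrm{pr}_2^{-1}Z$ is null.

Given $\varepsilon>0$, choose an open set $O\supseteq Z$ with $\mu_C(\overline O\setminus Z)<\varepsilon$. For each $b\in\Qb$, the closed set $\overline O\cap\{|t-b|\le s\}$ misses $Z$, so it has measure less than $\varepsilon$. Fix a large $i$, and apply (H2) to the conjugates of the sequence $(z_j)_j$ over a field containing all conjugates of $z_i$. For large $j$, the proportion of conjugates of $(z_i,z_j)$ in the open set $\{|t_1-t_2|<s\}\cap\mathrm{pr}_2^{-1}O$ is less than $\varepsilon$. These pairs contain a generic small sequence. By (H2), the open set has measure at most $\varepsilon$.
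\end{proof}

\subsection{Heights invariant under torsion translations}

\begin{lemma}\label{invariant}
Let $B$ be $\Gm$ or an elliptic curve. Let $h$ be a height on $\overline B$ that has a generic small sequence and is invariant under translation by infinitely many torsion points. Then $h(P)=\lambda\hat h(P-P_0)$ on $B(\Qb)$, for some $\lambda>0$ and $P_0\in B(\Qb)\otimes\R$.
\end{lemma}
\begin{proof}
We have $h(P)=\lim h(P+a)$ along a sequence of distinct torsion points $a$, and we compute the limit by (H2).

Let $B$ be elliptic. The canonical metric on the line bundle of $h$ gives a height $\lambda\hat h(\cdot-P_0)$ with $P_0\in B(\Qb)$. This differs from $h$ by a finite weighted sum of Galois averages of continuous functions. The limit measures of torsion points are translation invariant, so the difference is constant. Both infima are $0$, so the constant is $0$.

For $B=\Gm$ we use the roof function, as in \cite{BPRS}. Let $\lambda$ be the degree of the line bundle. Over a field of definition $\KK'$, write $h(P)=\sum_vn_v\langle G_v(P)\rangle$. Here $n_v=[\KK'_v:\Q_v]/[\KK':\Q]$, the brackets denote the mean over conjugates, and $G_v$ is subharmonic. The function $G_v-\lambda\log^+|\cdot|_v$ is continuous on $\PP^{1,\an}$, and zero for almost all $v$. Taking the limit gives
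\[h(P)=\sum_vn_v\langle\psi_v(\log|P|_v)\rangle,\]
where $\psi_v(s)$ is the mean of $G_v$ on the circle, or its value at the Gauss point, of radius $\exp s$. Each $\psi_v$ is convex.

For $0\le\theta\le\lambda$ put $\vartheta_v(\theta)=\inf_s(\psi_v(s)-\theta s)$ and $\vartheta=\sum n_v\vartheta_v$. These functions are concave. The product formula gives $\vartheta\le\inf_{B(\Qb)}h=0$, while $\vartheta(0)=h(0)\ge0$ and $\vartheta(\lambda)=h(\infty)\ge0$. So $\vartheta=0$, and each $\vartheta_v$ is affine: $\vartheta_v(\theta)=b_v-\theta s_v$ with $\sum n_vb_v=\sum n_vs_v=0$. It follows that $\psi_v(s)=b_v+\lambda\max(s-s_v,0)$. The $S$-unit theorem provides $P_0\in\KK'^\times\otimes\R$ with $\log|P_0|_v=s_v$ for all $v$.
\end{proof}

\section{Small points on curves}\label{sec:curves}

In this section we prove Theorem \ref{main2}. Let $x_i\in C(\LL)_\delta$ be distinct points with $h(x_i)\to0$. We must show that $h$ is $\LL$-special. We may assume that $h$ is defined over $\KK$, and we keep the notation of Section \ref{sec:sen}.

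\subsection{A divisible group of correspondences}
The group $\GG$ acts on the set of $G_\LL$-orbits in $C(\Qb)$. Let $X_i=G_\LL x_i$, and let $n_i$ be the least $n$ such that $\GG_n$ fixes $X_i$. Northcott's theorem gives $n_i\to\infty$. By Lemma \ref{generate}, after passing to a subsequence, there is a place $w$ such that $I_{n_i-1-c_0}$ moves $X_i$ for every $i$. Put $\tilde A=\fI_w/\Lambda_w$. For $a\in\tilde A$ and large $i$, write $aX_i$ for $\exp(p^{n_i}a)X_i$.

Fix a non-principal ultrafilter on the indices; ``almost all $i$'' and limits in $i$ refer to it. Let $\FF\supset\Qb$ be the ultrapower of $\Qb$, an algebraically closed field. We represent a point $z$ over $\FF$ by a sequence $(z_i)$. If $z$ has Zariski closure $Y$ over $\Qb$, then $(z_i)$ has a subsequence that is generic in $Y$. This subsequence can be chosen to satisfy eventually each of countably many conditions that hold for almost all $i$.

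The $x_i$ define $x\in C(\FF)$, and the $aX_i$ define sets $aX\subset C(\FF)$ of at most $\delta$ points. These points are small and do not lie in $C(\Qb)$. Distinct orbits are disjoint, so $aX\cap X=\emptyset$ for some $a$. Let $\cK$ be the algebraic closure of $\Qb(x)$ in $\FF$, and put
\[D_a=aX\cap C(\cK).\]
Let $y_a$ be the point defined by $D_a$ on a symmetric power of $C$. Put $\cK_0=\Qb(y_0)$ and $\cK_\infty=\Qb(y_a:a\in\tilde A)\subset\cK$. Let $C'$ be the curve with function field $\cK_0$, and $y\in C'(\cK)$ its tautological point.

The field $\Qb(z:z\in D_0)$ is finite and Galois over $\cK_0$. On the corresponding curve, the heights $h(z)$ with $z\in D_0$ are proportional by (H3), and their sum is Galois invariant. Its norm is therefore a height $h'$ on $C'$ whose pull-back is proportional to that of $h$. In particular $y$ is small. We call an absolute value on $\cK$ \emph{admissible} if it extends that of $\Qb\subset\C_p$ and its restriction to $\cK_0$ is a point of $\supp\mu_{C'}$. Such absolute values exist, since $C'(\Qb)$ is null.

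\begin{prop}\label{tower}
The rule $b(y_a)=y_{a+b}$ defines an action of $\tilde A$ on $\cK_\infty$ over $\Qb$, with image $A\cong(\Q_p/\Z_p)^d$ for some $d\ge1$. All the points $ay$ are small. Put $A_k=A[p^k]$. There is $c_2>0$ such that, for every admissible absolute value,
\begin{equation}\label{close}
|ag/g-1|\le r_k:=\exp(-c_2/|A_k|)\qquad(k\ge0,\ a\in A_k,\ g\in\cK_\infty^\times).
\end{equation}
\end{prop}
\begin{proof}
Fix $j$, and put $j'=j+c_1$, $u_i=u(n_i,j)$ and $Z=\bigcup_{a\in\tilde A[p^{j'}]}aX$. By \eqref{sen}, an element $\gamma\in\Gamma(u_i-2)$ defines an element $b$ of $\tilde A[p^{j'}]\cong I_{n_i-j'}/I_{n_i}$. For $\tau\in G_{\LL_{j'}}$, the conjugate $\tau^{-1}\gamma\tau$ maps $aX_i$ to $(a+b)X_i$, by \eqref{central}. Call $\tau$ \emph{good at $i$} if $\tau^{-1}\Gamma(u_i-1)\tau$ preserves $\{z_i:z\in Z\cap C(\cK)\}$.

We claim that the Haar measure of the set of $\tau$ that are not good tends to $0$. Otherwise there are $z\in Z\cap C(\cK)$ and $z'\in Z\setminus C(\cK)$ such that $\tau z_i'\in\Gamma(u_i-1)\tau z_i$ on a set of $\tau$ whose measure has positive limit. Apply Lemma \ref{metric} to $t(\tau z_i)-\beta$, with $\beta\in\Qb$ and $N=|Z|!$. It gives $r<1$ such that, for each $S$ and almost all $i$, these conjugates $\tau(z_i,z_i')$ lie in $\cN_{r,S}$. But $(z,z')$ is small and Zariski dense in $C\times C$. This contradicts Lemma \ref{separate}.

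If $\tau$ is good and $\gamma\in\Gamma(u_i-1)$, then $\tau^{-1}\gamma\tau$ maps $y_{a,i}$ to $y_{a+b,i}$ for all $a\in\tilde A[p^{j'}]$. Given $b\in\tilde A[p^j]$, choose $\gamma_i\in\Gamma(u_i)$ defining $b$, and choose good $\tau_i$. The sequence $(\tau_i^{-1}\gamma_i\tau_i)$ is an automorphism of $\FF$ over $\Qb$. It preserves small points and sends $y_a$ to $y_{a+b}$. As $j$ is arbitrary, the action exists. It is non-trivial, because $D_a\ne D_0$ for some $a$. So $A$ is a non-zero quotient of $\tilde A$, and has the stated form.

Now let $k\le j$ and $b\in\tilde A[p^k]$, and let $g\ne0$ lie in the field generated by the $y_a$ with $a\in\tilde A[p^j]$. For almost all $i$ and every good $\tau$, the group $\Gamma(u(n_i,k)-1)$ acts on the orbit of $\tau g_i$ through a subquotient of $A_{k+c_1}$. Moreover some element of $\Gamma(u(n_i,k))$ maps $\tau g_i$ to $\tau(bg)_i$. Lemma \ref{metric} gives
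\[|\tau(bg/g)_i-1|\le p^{-1/(e|A_{k+c_1}|)}.\]
Apply (H2) to a cover of $C'$ on which $bg/g$ is a rational function. This closed condition then holds on the support of the limit measure. By \eqref{support}, it holds for every admissible absolute value.

The kernel of $\tilde A\to A$ is the sum of a divisible group and a finite group. So there is $c_3$ such that the image of $\tilde A[p^{k+c_3}]$ contains $A_k$ for all $k$. This gives \eqref{close}.
\end{proof}

Put $\cK_k=\Qb(ay:a\in A_k)$. Since $A$ is abelian and acts faithfully, no non-trivial element of $A$ fixes $y$.

\subsection{Finite equivalence relations}

\begin{prop}\label{finite}
For every $k$, the field $\cK_0$ contains a non-constant element fixed by $A_k$.
\end{prop}
\begin{proof}
Let $\Delta\subset C'\times C'$ be the union of the Zariski closures of the points $(y,ay)$, for $a\in A_k$. It is a symmetric correspondence, finite over both factors. Let $R\subset C'(\cK)$ be the class of $y$ for the equivalence relation generated by $\Delta$. We claim that $R$ is finite.

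If $z\in R$ and $(z,z')\in\Delta(\cK)$, then $(z,z')=\phi(y,ay)$ for some $a\in A_k$ and some automorphism $\phi$ of $\cK/\Qb$. By (H3) and induction, the two pull-backs of $h'$ to the closure $Y_z$ of $(y,z)$ are proportional for every $z\in R$. In particular $Y_z$ has a generic small sequence. Furthermore, for every admissible absolute value,
\begin{equation}\label{chain}
|g(z)/g(y)-1|\le r_k\qquad(z\in R,\ g\in\Qb(C')^\times).
\end{equation}
Indeed, if \eqref{chain} holds for $z$, then $z$ and $y$ define the same point of $C'^{\an}$. So $|\phi(\cdot)|$ is admissible, and \eqref{close} with the ultrametric inequality gives \eqref{chain} for $z'$.

Suppose that $R$ is infinite. Then there are infinitely many curves $Y_z$. They are the components of the iterates of $\Delta$, so they are permuted by $G_{\KK'}$, where $\KK'$ is a field of definition of $C'$, $h'$ and $\Delta$. Fix $r\in(r_k,1)$ and form the sets $\cN_{r,S}$ for $C'$. By \eqref{support} and \eqref{chain}, the interior of each $\cN_{r,S}$ has full measure on each $Y_z$. By (H2), for each $S$ the curve $Y_z$ has infinitely many points, of height tending to $0$, with at least half of their $G_{\KK'}$-conjugates in $\cN_{r,S}$. Letting $z$ vary and $S$ grow, we get a generic small sequence in $C'\times C'$ that contradicts Lemma \ref{separate}. So $R$ is finite.

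The set $R$ is stable under $\Gal(\cK/\cK_0)$, and under every extension to $\cK$ of an element of $A_k$. For non-constant $t\in\Qb(C')$, the coefficients of $\prod_{z\in R}(T-t(z))$ thus lie in $\cK_0$ and are fixed by $A_k$. They are not all constant.
\end{proof}

\subsection{The monodromy normalizes $A$}
We now use the generic discs $\DD_E$ of Appendix \ref{app}. For an admissible absolute value, $\cK_0$ is not contained in the closure $\C_p$ of $\Qb$. Otherwise \eqref{close} would give $|ag-g|\le r_k\inf_{b\in\Qb}|g-b|=0$ for all $g\in\cK_0$ and $a\in A_k$. Since $\C_p$ is algebraically closed, Lemma \ref{disc} applies to every function field in one variable inside $\cK$.

\begin{prop}\label{rolle}
Let $j\ge0$, $a\in A$ and $\nu\in\Gal(\cK/\cK_j)$. There is $b\in A$ such that $\nu a=b$ on $\cK_j$.
\end{prop}
\begin{proof}
Say $a\in A_k$. There are finitely many embeddings $\phi_\nu=\nu a|_{\cK_j}$. Fix an admissible absolute value. Each $|\nu(\cdot)|$ is admissible too, so $\dist(\phi_\nu)\le r_k$ by \eqref{close}. Replacing $|\cdot|$ by a suitable $|\nu_0(\cdot)|$, we may assume that $\dist(\phi_\nu)\le\dist(\phi_1)$ for all $\nu$.

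Let $l\ge j,k$ be large, and put $E=\cK_l$ and $E'=E^{A_l}$. Restriction $\DD_E\to\DD_{\cK_j}$ maps the closed disc of radius $r_k$ onto a closed disc centred at the origin. The image contains $\phi_1$, hence every $\phi_\nu$. So $\phi_\nu$ extends to some $\phi\in\DD_E$ with $\dist(\phi)\le r_k$. Lemma \ref{disc}(iii) gives
\[\dist(\phi|_{E'})\le\prod_{m=k+1}^{l}r_m^{|A_m|-|A_{m-1}|}\le\exp(-c_2(l-k)/2)<p^{-1/(p-1)}.\]
By Proposition \ref{finite} there is a non-constant $\Phi\in\cK_0\cap E'$. It satisfies $\phi\Phi=\nu a\Phi=\Phi$. By Lemma \ref{disc}(iv), $\phi$ is the identity on $E'$. Thus $\phi\in\Gal(E/E')=A_l$.
\end{proof}

The case $j=0$ shows that $\cK_\infty/\cK_0$ is Galois. Put $U_j=\Gal(\cK_\infty/\cK_j)$. The proposition gives $U_jA\subseteq AU_j$, so $AU_j$ is a subgroup of finite index of the group $AU_0$. A divisible group acts trivially on any finite set. Hence every conjugate of $A$ in $AU_0$ lies in $AU_j$. Now $A\cap U_0=1$ and $\bigcap_jU_j=1$, so $\bigcap_jAU_j=A$. Therefore \emph{$U_0$ normalizes $A$}. Since $\nu(ay)=(\nu a\nu^{-1})y$ for $\nu\in U_0$, the group $U_j$ is the centralizer of $A_j$ in $U_0$.

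\begin{prop}\label{bounded}
We have $\cK_\infty=\cK_2$.
\end{prop}
\begin{proof}
Let $C_k$ be the curve whose function field is the fixed field of $A_kU_2$. For $l\ge k$, the map $C_k\to C_l$ has degree $[A_l:A_k]$. It is Galois if and only if $(\nu-1)A_l\subseteq A_k$ for all $\nu\in U_2$, where $\nu$ acts by conjugation. In particular $C_k\to C_{k+2}$ is Galois with group $(\Z/p^2\Z)^d$. By the Hurwitz formula there is $k_0$ such that the $C_k$ with $k\ge k_0$ all have genus $1$, or all have genus $0$.

In genus $1$, the maps $C_{k_0}\to C_l$ are unramified, hence Galois. In genus $0$, the group $(\Z/p^2\Z)^d$ embeds in $\mathrm{PGL}_2(\Qb)$, so $d=1$ and $C_k\to C_{k+2}$ is a power map in suitable coordinates. The two ramification points of $C_k\to C_{k+1}$ then map to those of $C_{k+1}\to C_{k+2}$. So $C_{k_0}\to C_l$ is a power map, and is again Galois.

In both cases $(\nu-1)A\subseteq A_{k_0}$ for $\nu\in U_2$. The left side is divisible, so it vanishes. Thus $U_2=\bigcap_jU_j=1$.
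\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Let $Y$ be the curve with function field $\cK_\infty$. The infinite divisible torsion group $A$ acts faithfully on $Y$. Hence $Y=\overline B$, where $B$ is $\Gm$ or an elliptic curve, and $A$ acts by translations. Let $h_Y$ be the pull-back of $h'$. By Proposition \ref{tower} and (H3), $h_Y\circ a$ is proportional to $h_Y$. As $a$ has finite order, they are equal. Lemma \ref{invariant} now gives condition (a), where $D$ has function field $\cK_\infty(z:z\in D_0)$.

The tautological point $P\in B(\FF)$ is a rational function, over some number field $\KK'$, of finitely many $y_b$. Its translate by $a$ is the same function of the $y_{a+b}$. Each $y_{b,i}$ has degree at most $\delta!$ over $\LL$. Specializing to a suitable $i$ and subtracting, we see that the points of $A\subset B[p^\infty]$ have bounded degree over $\LL\KK'$. Choose non-zero $a_k\in A$ with $pa_{k+1}=a_k$. The increasing fields $\LL\KK'(a_k)$ stabilize, which gives condition (b).
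\end{proof}

\section{Small points on algebraic groups}

Let $B$ be as in Theorem \ref{main3}. Write $[P]$ for the class of $P$ in $\mathcal V=B(\Qb)\otimes\Q$. On $\mathcal V$, either $\hat h$ or $\hat h^{1/2}$ is a Galois invariant norm. Enlarging $\KK$, we assume that $B[p^2]$ is rational, that $B$ has split semistable reduction above $p$, and that $\GG$ is uniform.

\subsection{The last layers}

\begin{prop}\label{top}
Fix $k$ and $\delta_1$. There are $\varepsilon>0$ and $m_0$ with the following property. If $m\ge m_0$, if $Q\in B(\Qb)$ has degree at most $\delta_1$ over $\LL_m$, and if $\hat h(Q)<\varepsilon$, then the $G_{\LL_m}$-orbit of $[Q]$ is stable under $G_{\LL_{m-k}}$.
\end{prop}
\begin{proof}
Otherwise Lemma \ref{generate} and \eqref{sen} give a place $w$, a small sequence $Q_i$, integers $m_i\to\infty$ and $\gamma_i\in\Gamma(u_i)$, where $u_i=u(m_i,k+c_0)$, such that $\gamma_i$ moves the $G_{\LL_{m_i}}$-orbit of $[Q_i]$. For $\tau\in G_{\LL_{k+c_0}}$, the point $\tau^{-1}\gamma_i\tau Q_i$ lies in $\gamma_iG_{\LL_{m_i}}Q_i$, by \eqref{central}. It therefore takes some value $Q_i'$ for a proportion at least $1/\delta_1$ of these $\tau$. The points $R_i=Q_i'-Q_i$ are small and not torsion, and for such $\tau$ we have $\tau R_i=\gamma_i\tau Q_i-\tau Q_i$.

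Let $M$ be generated over $K$ by the $\Gamma(u_i-1)$-orbit of $\tau Q_i$. This orbit has bounded size, by \eqref{sen}. Lemma \ref{metric} gives $|\gamma_ig/g-1|\le r$ on $M^\times$, with $r<1$ independent of $i$ and $\tau$. By Raynaud's uniformization \cite{BL}, $B(M)$ is an equivariant quotient of $\mathbf T(M)\mathcal B(\cO_M)$, where $\mathcal B$ is an extension of an abelian scheme over $\cO_K$ by a split torus $\mathbf T$. (This is clear for $\Gm$.) Hence $\tau R_i$ lies in the polydisc of radius $r$ of the formal group. For a fixed large $s$, a proportion of the conjugates of $p^sR_i$ that is bounded below lies in a closed polydisc $O$, contained in an open polydisc $O'$ without non-zero torsion.

Pass to a subsequence of $(p^sR_i)$ that is generic in a subvariety $Y$. By Zhang's theorem \cite{Zh98}, $Y$ is a torsion translate of a subgroup, and it has positive dimension. By (H2), some conjugate $Y'$ of $Y$ has $\mu_{Y'}(O)>0$. But (H2) for a generic sequence of torsion points gives $\mu_{Y'}(O')=0$, a contradiction.
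\end{proof}

\subsection{Removing the torsion cocycle}
Write the maximal divisible subgroup of $B(\LL)[p^\infty]$ as $V/T$, where $T$ is a lattice in a $\Q_p$-representation $V$ of $\GG$. Put $W=\Hom(\fg,V)$. We replace the operator $\tau-g$ attached to a central element in \cite{CT} by elements of $\Z[\GG]$ that annihilate $W$. The \emph{length} of such an element is the sum of the absolute values of its coefficients.

\begin{lemma}\label{cocycle}
Let $m\ge1$, and let $\xi\in\Z[\GG]$ annihilate $W$. Then $p^2\xi$ annihilates every continuous cocycle $\kappa:\GG_m\to V/T$, for the action $(g\kappa)(\sigma)=g\kappa(g^{-1}\sigma g)$.
\end{lemma}
\begin{proof}
Consider the groups
\[J=\{(v,\sigma)\in V\rtimes\GG_m:v+T=\kappa(\sigma)\},\qquad J'=p^{-2}T\cdot J.\]
A commutator in $\GG_m$ is a $p^2$-th power there. So a commutator in $J$ is a $p^2$-th power times an element of $T=p^2(p^{-2}T)$. Also $[J,p^{-2}T]\subseteq T$. Thus the torsion-free analytic pro-$p$ group $J'$ is powerful, hence uniform \cite[Theorem 4.5]{DDMS}, and $\log J'$ is an additive group.

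We have $\log(v,\sigma)=(\ell(\sigma)v,\log\sigma)$, where $\ell(\sigma)=\sum_{j\ge0}(1-\sigma)^j/(j+1)$ is an automorphism of $T$. It foll\ows that $X\mapsto p^2\ell(\exp X)\kappa(\exp X)$ lies in $\Hom(p^m\Lambda,V/T)$. The resulting map on cocycles is $\GG$-equivariant, and its kernel is killed by $p^2$. Its target is a quotient of $W$.
\end{proof}

\begin{lemma}\label{length}
There are $c_4\ge2$ and $m_0$ such that, for $\sigma\in\GG_{m_0}$ and $N\in\Z$, some element of $\Z[\GG]$ of length at most $c_4$ acts on $W$ as $N(\sigma-1)$.
\end{lemma}
\begin{proof}
Let $\mathfrak a\subseteq\mathrm{End}(W)$ be spanned by the operators $gX$ with $g\in\GG$ and $X\in\Lambda$, and choose a basis $g_1X_1,\dots,g_sX_s$. For $\sigma$ near $1$, the operator $\sigma-1$ lies in $\mathfrak a$. The analytic map $(t_j)\mapsto\sum_jg_j(\exp(t_jX_j)-1)$, from a neighbourhood of $0$ in $\Z_p^s$ to $\mathfrak a$, has invertible differential at $0$. So its image contains an open subgroup of $\mathfrak a$. Take $c_4=2s+2$.
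\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
(i) Put $\delta_1=\delta^{3c_4}$ and $k=v_p(\delta_1!)+1$, and take $m_0$ as in Proposition \ref{top} and Lemma \ref{length}. Let $P\in B(\LL)_\delta$ have small height. Let $m\ge m_0$ be least such that $\GG_m$ fixes the $G_\LL$-orbit of $[P]$. The stabilizer $H$ of $[P]$ in $G_{\LL_m}$ has index at most $\delta$ and surjects onto $\GG_m$.

Replace $P$ by the sum of its $(H\cap G_\LL)$-conjugates. The torsion-valued cocycle $\gamma\mapsto\gamma P-P$ on $H$ then factors through $\GG_m$. As $\GG_m$ is pro-$p$, we can add a torsion point to $P$ to make its values $p$-primary. These values are fixed by $\gamma^{\delta!}$ for all $\gamma\in G_\LL$. On the Tate module, $\gamma^{\delta!}-1$ is a unit times $\delta!(\gamma-1)$, because $\gamma\equiv1\bmod p^2$. So $\delta!$ times each value lies in $B(\LL)$. After multiplying $P$ by a bounded integer, we may therefore assume that the cocycle comes from some $\kappa:\GG_m\to V/T$.

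Suppose that $m>m_0$. Let $\Sigma$ be the closed subgroup of $G_\KK$ generated by the $\delta_1!$-th powers of elements of $G_{\LL_{m-k}}$. Its image in $\GG$ is $\GG_{m-1}$. Let $\xi\in\Z[G_\KK]$ have length at most $3c_4$ and annihilate $W$. By Lemma \ref{cocycle}, the point $p^2\xi P$ is fixed by the intersection of at most $3c_4$ conjugates of $H$. So it has degree at most $\delta_1$ over $\LL_m$. If $\hat h(P)$ is small enough, independently of $m$, Proposition \ref{top} shows that $[\xi P]$ has at most $\delta_1$ conjugates over $\LL_{m-k}$. It is then fixed by $\Sigma$.

Let $\sigma\in\Sigma$. By Lemma \ref{length}, choose $\xi_j\in\Z[G_\KK]$ of length at most $c_4$ acting on $W$ as $2^j(\sigma-1)$, with $\xi_0=\sigma-1$. Apply the previous paragraph to the elements $2\xi_j-\xi_{j+1}$. In $\mathcal V/\mathcal V^\Sigma$ we obtain
\[\xi_j[P]=2^j(\sigma-1)[P]\qquad(j\ge0).\]
The left side takes finitely many values, so $(\sigma-1)[P]\in\mathcal V^\Sigma$. Since $\Sigma$ acts on $[P]$ through a finite group, averaging gives $[P]\in\mathcal V^\Sigma$. This contradicts the minimality of $m$. So $m=m_0$, and we may take $\KK'=\LL_{m_0}$.

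(ii) Let $\mathfrak z$ be the centre of $\fg$, and let $V_0\subseteq V$ be its generalized weight space of weight $0$. Then $\fg=\mathfrak z+[\fg,\fg]$ acts on $V_0$ with trace zero, so $\det V_0$ has finite order. The Weil bounds for Frobenius eigenvalues force $V_0=0$. Hence some element of $\mathfrak z$ is invertible on $V$. Exponentiating a small multiple of it, we find a central $\theta\in\GG_{m_0}$ such that $\theta-1$ is surjective on $V/T$, with finite kernel.

Take $P$ and $\kappa$ as in (i), with $m=m_0$. Adding a torsion point to $P$, we may assume $\kappa(\theta)=0$. Then $(\theta-1)\kappa(\sigma)=(\sigma-1)\kappa(\theta)=0$ for all $\sigma$. So a bounded multiple of $P$ is fixed by $H$, and has bounded degree. Northcott's theorem concludes.

(iii) Return to the original extension $\LL/\KK$. By (i), the classes of all elements of $\LL^\times$ of small enough height are fixed by one open pro-$p$ subgroup $\GG'\subseteq\GG$. As before, we may assume that their cocycles take values in $\mu_{p^\infty}(\LL)$. If this group is finite, Northcott's theorem concludes. Otherwise argue as in (ii), taking for $\theta\in\GG'$ a power of the element given by (CE).
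\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Suppose that $x_i\in C(\LL)_\delta$ and $0<h(x_i)\to0$. By Theorem \ref{main2}, $h$ is $\LL$-special. After enlarging $\KK$, we get points $P_i\in B(\Qb)$ of bounded degree over $\LL$ with $h(x_i)=\lambda\hat h(P_i-P_0)$. Then $\hat h(P_i-P_j)\to0$ as $i,j\to\infty$. By Theorem \ref{main3}(ii), $P_i-P_j$ is torsion for large $i,j$. So $h(x_i)$ is eventually constant, a contradiction.
\end{proof}

\section{Examples}

\subsection{Galois representations}

\begin{prop}\label{fields}
Conditions {\rm(LPTR)} and {\rm(NC)} imply {\rm(IG)}. For the fields in the first paragraph of Corollary \ref{cor}, {\rm(IG)} holds and $\fg$ is reductive.
\end{prop}
\begin{proof}
Let $\mathfrak n=\sum_w\fI_w$, an ideal of $\fg$. Under (LPTR), the decomposition group at some $w$ has Lie algebra $\fI_w$. Then (NC) says that the conjugates of $\Lambda_w$ span $\Lambda/p\Lambda$, and Nakayama's lemma gives $\mathfrak n=\fg$.

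In general $\fg/\mathfrak n$ has no non-zero abelian quotient, since a $\Z_p$-extension of a number field has infinite inertia at some place above $p$. This settles the CM cases, in which $\fg$ is abelian. In the other cases, $\fg$ is the sum of the scalars $\Q_p$ and a simple algebra $\mathfrak s$ \cite{Serre,Ribet}. The Sen operator lies in $\fI_w\otimes\C_p$ \cite{Sen73}, and it is not scalar, because the Hodge--Tate weights are distinct. So $\mathfrak n\supseteq\mathfrak s$, and therefore $\mathfrak n=\fg$.
\end{proof}

\subsection{Heights that are not special}
Let $h$ be $\LL$-special. By (H2), at an archimedean place, $\supp\mu_C$ is either the whole curve or the image under $\pi$ of the preimage under $\pi'$ of a circle. In particular it is semialgebraic.

\begin{proof}[Proof of Corollary \ref{cor}]
The first assertion is Proposition \ref{fields}. For the others, we check that the relevant height is not $\LL$-special and apply Theorem \ref{main2}.

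(i) Preperiodic points have canonical height $\hat h_f=0$, and only finitely many iterated preimages of a point have $\hat h_f\ge\varepsilon$. Suppose that $\hat h_f$ is $\LL$-special. It has infinitely many zeros, so after a translation we may take $P_0=0$. The correspondence $D$ gives a non-constant point $P\in B(\overline{\Qb(z)})$. Let $\omega$ be the pull-back of an invariant differential by $P$.

Let $\phi$ be an automorphism of $\overline{\Qb(z)}$ over $\Qb$ sending $z$ to $z$ or to $f(z)$. The closure of $(P,\phi P)$ is a curve in $B^2$ with infinitely many torsion points, hence a translate of a subgroup. So $\phi\omega\in\Qb^\times\omega$. Therefore some power $\eta=\omega^N$ is a rational pluridifferential on $\PP^1$, and $f^*\eta\in\Qb^\times\eta$.

Put $\alpha(x)=1+\mathrm{ord}_x(\eta)/N$. Then $\alpha(x)=\deg_x(f)\,\alpha(f(x))$, and $\alpha=1$ at almost all points. If $x$ has infinite backward orbit, $1/\alpha(x)$ is thus a positive integer; otherwise $\alpha(x)=0$. So $f$ is a self-covering of the orbifold with weights $1/\alpha$. Such a map is conjugate to a power, signed Chebyshev or Latt\`es map \cite[\S9]{DH}.

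(ii) These parameters are the zeros of the height attached to the adelic Mandelbrot set \cite{BD}. Its archimedean measure has as support the boundary of the Mandelbrot set. The complement of this boundary has infinitely many components, so the support is not semialgebraic.

(iii) If $\fg=[\fg,\fg]$, then $\det V$ has finite order, for every $B$ and after any finite extension of $\KK$. The Weil bounds give $V=0$, so condition (b) always fails.
\end{proof}

\appendix
\section{Generic discs}\label{app}

Let $\Omega\supset\C_p$ be complete and algebraically closed, with $|\Omega^\times|=\R_{>0}$. Let $E\subset\Omega$ be a function field in one variable over $\Qb$, not contained in $\C_p$. For an embedding $\phi:E\to\Omega$ over $\Qb$, put
\[\dist(\phi)=\sup_{g\in E^\times}|\phi g/g-1|,\qquad\DD_E=\{\phi:\dist(\phi)<1\}.\]
The set $\DD_E$ is Dwork's generic disc, and (iv) below is a form of the $p$-adic Rolle theorem.

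\begin{lemma}\label{disc}\leavevmode
\begin{itemize}
\item[(i)] There is a bijection $z\mapsto\phi_z$ from the open unit disc of $\Omega$ onto $\DD_E$, with $\dist(\phi_z)=|z|$.
\item[(ii)] For a subfield $E'\subseteq E$ of finite index containing $\Qb$, restriction $\DD_E\to\DD_{E'}$ is given by a series in $z\cO_\Omega[[z]]$. In particular, it maps closed discs centred at $0$ onto closed discs centred at $0$.
\item[(iii)] If $E/E'$ is Galois with group $H\subset\DD_E$, then $\dist(\phi|_{E'})\le\prod_{b\in H}\max(\dist(\phi),\dist(b))$ for all $\phi\in\DD_E$.
\item[(iv)] If $\dist(\phi)<p^{-1/(p-1)}$ and $\phi$ fixes a non-constant element of $E$, then $\phi$ is the identity.
\end{itemize}
\end{lemma}
\begin{proof}
By Temkin's uniformization theorem \cite[Theorem 6.3.1]{Tem}, the completion $\hat E$ is a finite unramified extension of the completion $E_1$ of $\C_p(t)$, for some $t\in\hat E\setminus\C_p$. Write $\hat E=E_1(\theta)$, where $\theta$ is a root of a monic integral polynomial $F$ with separable irreducible reduction. Choose $\lambda\in\Omega$ with $|\lambda|=\inf_{b\in\C_p}|t-b|>0$.

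Substituting $t+\lambda z$ for $t$ defines a homomorphism $\Theta$ on $\C_p(t)$ such that
\begin{equation}\label{taylor}
\Theta g\in g\cdot(1+z\cO_\Omega[[z]]).
\end{equation}
It suffices to check this for $g=t-b$. The map $\Theta$ extends to $E_1$ by continuity. Hensel's lemma gives a unique root $\Theta\theta\in\theta+z\cO_\Omega[[z]]$ of $\Theta F$. The powers $\theta^j$ with $j<\deg F$ form an orthonormal basis of $\hat E$ over $E_1$, so \eqref{taylor} holds on $\hat E$.

(i) Put $\phi_zg=(\Theta g)(z)$. Then $\dist(\phi_z)\le|z|$, and the elements $t-b$ give equality. Conversely, any $\phi\in\DD_E$ is an isometry and extends to $\hat E$. Put $z=(\phi t-t)/\lambda$. Then $|z|\le\dist(\phi)$ and $\phi=\phi_z$ on $E_1$. The roots $\phi\theta$ and $\phi_z\theta$ of $\phi F$ have the same reduction, so they are equal.

(ii) If $t',\lambda'$ are the data for $E'$, the series is $(\Theta t'-t')/\lambda'$. By (i) it is bounded by $|z|$ on the open disc.

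(iii) This series vanishes at the distinct points $z_b$ corresponding to the $b\in H$. So it is divisible by $\prod_b(z-z_b)$ in $\cO_\Omega[[z]]$.

(iv) By construction $\Theta g=g+\lambda z\,\partial g+\cdots$, where $\partial$ is a continuous derivation of $\hat E$ with $\partial t=1$. We have $(\Theta g)'=\lambda\Theta(\partial g)$, since both sides are continuous derivations that agree on $t$. If $g\in E$ is non-constant then $\partial g\ne0$, as otherwise $\partial$ would vanish on $E$. Write $\Theta g=\sum a_nz^n$. Applying \eqref{taylor} to $\partial g$ gives $|na_n|\le|a_1|\ne0$. Hence $|a_nz^n|<|a_1z|$ for $n\ge2$ and $0<|z|<p^{-1/(p-1)}$, and so $\phi_zg\ne g$.
\end{proof}

\end{document}
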